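\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{hypo}[equation]{Hypothesis}
\newtheorem{example}[equation]{Example}
\newtheorem{convention}[equation]{Convention}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}
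\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Semistable reduction for $F$-crystals:\\ Lattices and Hodge polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over a perfect field of characteristic $p>0$. We prove an integral form of the semistable reduction theorem: after a generically \'etale alteration, any locally free $F$-crystal on $X$ with overconvergent isocrystal extends to a locally free log-$F$-crystal on a smooth projective compactification. We then show that any overconvergent $F$-isocrystal, after such an alteration and the addition of a constant summand, comes from a log-$F$-crystal whose Hodge polygon is constant on the whole compactification. In general neither the alteration nor the summand can be omitted.
\end{abstract}

\tableofcontents

\section{Introduction}

The semistable reduction theorem was conjectured by Shiho \cite{shiho} and proved by Kedlaya in the series beginning with \cite{ked1} and ending with \cite{ked4}; a shorter proof appears in \cite{ked-families}. It concerns isocrystals, that is, objects on which $p$ is invertible. Hodge polygons and $p$-divisible groups are attached instead to lattices in isocrystals. In this paper we prove the corresponding theorem for lattices, and study how much control one can keep over their Hodge polygons. We begin with the complex analytic picture that suggests the statements.

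\subsection{An analogy: Hodge bundles at infinity}

Let $Y$ be a smooth projective complex variety and $Z$ a strict normal crossings divisor. Consider a polarized variation of Hodge structures on $Y \setminus Z$ with unipotent local monodromy. It extends across $Z$ in two stages. Deligne's canonical extension \cite{deligne} prolongs the flat bundle to a bundle with logarithmic connection. Schmid's nilpotent orbit theorem \cite{schmid} then prolongs the Hodge filtration to a filtration by subbundles. One ends up with vector bundles on a projective variety, with the same Hodge numbers at every point.

In characteristic $p$, the first stage is the semistable reduction theorem. The second stage does not yet make sense, because an $F$-isocrystal has Newton polygons but no Hodge numbers. One must choose a lattice $M$, and then the Hodge numbers record the elementary divisors of Frobenius on $M$. Two things can go wrong. A lattice on an open set need not have a locally free extension, even across a point of a surface (Example~\ref{E:plane}). Moreover, on a locally free lattice the Hodge polygon can jump, and it may be that every lattice has such a jump (Example~\ref{E:elliptic}). We treat these two problems in turn.

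\subsection{Extension of $F$-crystals}

Let $X$ be a smooth variety over a perfect field of characteristic $p$, and let $\calE$ be an overconvergent $F$-isocrystal on $X$. Let $M$ be a locally free crystal, on a dense open subset, which is a lattice in $\calE$. Our first result (Theorem~\ref{T:semistable}) is that after a generically \'etale alteration, $M$ itself extends to a locally free log-crystal on a smooth projective compactification. No isogeny is needed.

One may also prescribe the generic Hodge polygon, subject only to Mazur's inequality (Theorem~\ref{T:Mazur}). In particular, an overconvergent $F$-isocrystal with generic slopes in $[0,1]$ comes, after an alteration, from a $p$-divisible group whose Dieudonn\'e crystal extends logarithmically (Corollary~\ref{C:BT}).

The obvious approach is to choose a coherent lattice on a formal lift and flatten it by a blowup. This does not work, because the special fibre of the blowup is not an alteration of the original variety. We instead change lattices by one factor of $p$ at a time. Each such step is governed by a subspace of a vector bundle in characteristic $p$, and so can be regularized by an alteration in characteristic $p$. The intermediate lattices need be neither horizontal nor globally defined; only the last one is.

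\subsection{Constant Hodge polygons}

Our second result (Theorem~\ref{T:Hodge}) is the following. Suppose that the generic slopes of $\calE$ lie in $[0,d)$ for an integer $d \geq 1$, as can always be arranged by a Tate twist. Then there is a constant isoclinic $F$-isocrystal $\calC$ such that, after a generically \'etale alteration, $\calE \oplus \calC$ has a locally free logarithmic lattice whose Hodge polygon is the same at all points of the compactification. The Hodge slopes belong to $\{0,1,d\}$. Thus every overconvergent $F$-isocrystal is potentially a direct summand of the isocrystal of a uniform log-$F$-crystal in the sense of Ogus \cite{ogus}.

The reason is that a constant isocrystal on a projective variety has many nonconstant lattices. Their Hodge polygons can be made to jump in a way complementary to the jumps of a given lattice in $\calE$. Gluing the two lattices along a torsion module then cancels the jumps.

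\subsection{Earlier work, and the scope of this paper}

The problem of extending crystals, as opposed to isocrystals, is raised at the end of \cite[\S 6.4]{ked1}. On curves, reflexive lattices are locally free; for lattices there see Katz \cite{katz}, and for semistable $p$-divisible groups see Trihan \cite{trihan}. In higher dimension the same argument gives local freeness only outside codimension $2$; see Esnault--Shiho \cite{es} and Krishnamoorthy--P\'al \cite{kp} for the difficulties this causes.

Several ideas below are borrowed. Successive elementary modifications go back to Langton \cite{langton}. Over perfect schemes, factoring an isogeny into such modifications after a blowup is the Demazure resolution of the Witt vector affine Grassmannian, as used by Zhu \cite{zhu} and Bhatt--Scholze \cite{bs}; Lemma~\ref{L:chain} is a form of their construction. The nonconstant lattices in $\calC$ generalize the supersingular pencils of Moret-Bailly \cite{mb}. Their use to present a torsion module is modeled on Raynaud's embedding of finite flat group schemes into abelian schemes \cite[Th\'eor\`eme~3.1.1]{bbm}.

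Our theorems are integral refinements of Kedlaya's theorem, which we use as a black box, and they are much easier to prove. They fall short of the main open problem about these objects, which is whether the irreducible ones over a finite field are of geometric origin up to twist. We return to this in Section~\ref{sec:end}.

\subsection{Structure of the paper}

In Section~\ref{sec:setup}, we fix notation and recall the results we use.

In Section~\ref{sec:ext}, we prove the extension theorem for lattices in a log-isocrystal. This does not involve Frobenius.

In Section~\ref{sec:frob}, we deduce semistable reduction for $F$-crystals, and construct lattices with given generic Hodge polygon.

In Section~\ref{sec:Hodge}, we construct lattices with constant Hodge polygon.

In Section~\ref{sec:end}, we list what remains open.

\section{Crystalline setup}
\label{sec:setup}

\subsection{Initial notations}

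\begin{convention}
Let $k$ be a perfect field of characteristic $p>0$, and put $W = W(k)$ and $K = W[1/p]$. A \emph{variety} is an integral separated scheme of finite type over $k$. Fix an integer $a \geq 1$. We write $\sigma$ for the absolute $p^a$-power Frobenius and for its lift to Witt vectors.
\end{convention}

\begin{defn}
An \emph{alteration} is a proper, surjective, generically finite morphism of varieties. It is \emph{separable} if it is generically \'etale. A \emph{smooth pair} $(Y,Z)$ consists of a smooth variety and a strict normal crossings divisor, possibly empty. For $Y$ a variety and $Z \subsetneq Y$ closed, a \emph{good alteration} of $(Y,Z)$ is a separable alteration $f: Y' \to Y$ such that $Y'$ is quasi-projective and $(Y', f^{-1}(Z)_{\mathrm{red}})$ is a smooth pair.
\end{defn}

Good alterations always exist, by de Jong's theorem \cite[Theorem~4.1]{dj-alt}. They can be chosen to dominate finitely many local alterations.

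\begin{lemma} \label{L:dominate}
Let $(Y,Z)$ be a smooth pair, let $V_1, \dots, V_s$ be dense open subsets, and let $Y_j \to V_j$ be separable alterations. Then there is a good alteration of $(Y,Z)$ whose restriction over each $V_j$ factors through $Y_j$.
\end{lemma}
\begin{proof}
By Nagata's theorem, $Y_j$ is dense and open in a variety $\overline{Y}_j$ proper over $Y$. As $Y_j$ is proper over $V_j$, it is the full inverse image of $V_j$ in $\overline{Y}_j$. Choose a finite separable extension of $k(Y)$ containing all of the $k(Y_j)$. It defines a point of $\overline{Y}_1 \times_Y \cdots \times_Y \overline{Y}_s$, whose closure is a separable alteration of $Y$. Apply de Jong's theorem to this closure and the inverse image of $Z$.
\end{proof}

The next observation lets us compare lattices at the generic point.

\begin{lemma} \label{L:generic}
Let $R \to R'$ be a map of $p$-torsion-free rings which is injective modulo $p$, and let $L$ be a finite projective $R$-module. If the image of $v \in L[1/p]$ in $L \otimes_R R'[1/p]$ lies in $L \otimes_R R'$, then $v \in L$.
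\end{lemma}
\begin{proof}
Take $n \geq 0$ minimal with $p^n v \in L$. If $n>0$, then $p^n v$ gives a nonzero element in the kernel of the injective map $L/pL \to L \otimes_R R'/pR'$.
\end{proof}

\subsection{Charts and lattices}

\begin{defn}
A \emph{chart} of a smooth pair $(Y,Z)$ consists of:
\begin{itemize}
\item the $p$-adic completion $A$ of a smooth $W$-algebra, with an identification of $\Spec A/pA$ with a dense open subset of $Y$;
\item elements $t_1, \dots, t_n \in A$ whose differentials form a basis of the continuous differentials;
\item an integer $m \leq n$ such that $t_1 \cdots t_m$ cuts out $Z$, and each of $t_1, \dots, t_m$ is prime or invertible in $A/pA$.
\end{itemize}
Charts form a basis of the topology of $Y$. We write $A_\eta$ for the $p$-adic completion of $A_{(p)}$. It is a discrete valuation ring with residue field $k(Y)$, and Lemma~\ref{L:generic} applies to $A \to A_\eta$.
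\end{defn}

\begin{defn}
Let $f: (Y',Z') \to (Y,Z)$ be a dominant morphism of smooth pairs, with $f^{-1}(Z) \subseteq Z'$ as sets. Let $B$ be a chart of $Y'$ which maps into a chart $A$ of $Y$. A \emph{lift} of $f$ is a $W$-algebra map $g: A \to B$, reducing to $f$, which sends each of $t_1, \dots, t_m$ to a unit times a monomial in the boundary coordinates of $B$.
\end{defn}

Lifts exist. Indeed, the images of $t_1, \dots, t_m$ have the required form modulo $p$, because they are invertible off $Z'$. Lift these expressions, lift the images of the other $t_i$ arbitrarily, and use that $A$ is formally \'etale over $W\langle t_1, \dots, t_n \rangle$. A composite of lifts is a lift, and a lift extends to a flat map $A_\eta \to B_\eta$.

\begin{convention}
A \emph{log-isocrystal} on $(Y,Z)$ will mean a locally free convergent log-isocrystal over $K$ in the sense of \cite{shiho}. By \cite[Theorem~6.4.1]{ked1}, on a chart $A$ such an object $\calE$ is a finite projective $A[1/p]$-module $\calE_A$ with a convergent integrable log-connection. Every lift $g: A \to B$ of a morphism $f$ yields an isomorphism
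\begin{equation} \label{eq:crystal}
g^* \calE_A \cong (f^* \calE)_B,
\end{equation}
and the isomorphisms for two lifts differ by the Taylor series of the connection.
\end{convention}

\begin{defn}
A \emph{log-crystal} is a crystal of finite locally free modules on the log-crystalline site of $(Y,Z)$ over $W$. By \cite[Theorem~6.2]{kato}, on a chart this amounts to a finite projective $A$-module $M_A$ with an integrable, topologically quasi-nilpotent log-connection. A \emph{lattice} in a log-isocrystal $\calE$ is a log-crystal $M$ with identifications $M_A[1/p] = \calE_A$ respecting the connections and changes of chart. Lattices can be pulled back, and \eqref{eq:crystal} carries $g^*M_A$ onto $(f^*M)_B$.

A \emph{generic lattice} in $\calE$ is a lattice $M$ in the restriction of $\calE$ to some dense open subset of $Y \setminus Z$. For every chart $A$ of $(Y,Z)$, it determines an $A_\eta$-lattice $M_{A,\eta}$ in the vector space $\calE_A \otimes_A A_\eta$. These lattices are again compatible with \eqref{eq:crystal}.
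\end{defn}

\subsection{Frobenius structures and Hodge polygons}

An \emph{$F^a$-isocrystal}, logarithmic or not, is an isocrystal $\calE$ with an isomorphism $\Phi: \sigma^* \calE \to \calE$. It is \emph{constant} if it is pulled back from $\Spec k$. We will use the semistable reduction theorem in the following form.

\begin{theorem}[Kedlaya {\cite[Theorem~2.4.4]{ked4}}] \label{T:Kedlaya}
Let $\calE$ be an overconvergent $F^a$-isocrystal on a smooth variety $X$. Then there exist a smooth pair $(Y,Z)$ with $Y$ projective, and a separable alteration $f: Y \setminus Z \to X$, such that $f^* \calE$ extends to a log-$F^a$-isocrystal $\overline{\calE}$ on $(Y,Z)$ with nilpotent residues.
\end{theorem}

We call $(Y,Z,f,\overline{\calE})$ a \emph{semistable model} of $\calE$. Its pullback along a good alteration of $(Y,Z)$ is again a semistable model.

Hodge polygons are most easily handled on the perfection.

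\begin{defn}
For $Y$ any variety, put $S = Y^{\perf}$ and $\WW = W(\calO_S)$; then $\sigma$ is an automorphism of both. A \emph{$\WW$-bundle} is a finite locally free $\WW$-module. A \emph{$\WW$-lattice} in a $\WW[1/p]$-module $E$ is a $\WW$-bundle $L \subset E$ with $L[1/p] = E$. By Lemma~\ref{L:generic}, an inclusion between $\WW$-lattices holds as soon as it holds at the generic point.

Suppose given an isomorphism $\Phi: \sigma^* E \to E$. For a geometric point $y$ of $S$, the \emph{Hodge slopes} of $L$ at $y$ are the integers $h_1 \leq \cdots \leq h_r$ such that the elementary divisors of $\Phi$, relative to $\sigma^* L_y$ and $L_y$, are $p^{h_1}, \dots, p^{h_r}$. The \emph{Hodge polygon} has vertices $(j, h_1 + \cdots + h_j)$. We say that $L$ has \emph{height in $[0,d]$} if
\[
p^d L \subseteq \Phi(\sigma^* L) \subseteq L.
\]
We write $\phi(L)$ for the $\WW$-lattice $\Phi(\sigma^* L)$. It has the same Hodge polygon as $L$ at every point.
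\end{defn}

\begin{remark} \label{R:semicontinuity}
The number $h_1 + \cdots + h_j$ is the largest $b$ such that $p^b$ divides $\wedge^j \Phi$ at $y$. Hence by Lemma~\ref{L:generic}, every Hodge polygon of $L$ lies on or above the generic one. Applying the same reasoning to $\det \Phi^{-1}$ shows that the endpoints agree.
\end{remark}

\begin{defn}
Let $(Y,Z)$ be a smooth pair. The Teichm\"uller map lifts the log structure from $S$ to each $W_n(S)$, making the latter a logarithmic divided power thickening \cite[(3.1)]{hk}. Evaluating a log-crystal $M$ on these thickenings gives a $\WW$-bundle $M^\flat$, compatibly with pullback and with $\sigma$. On a chart, $M^\flat$ is the base change of $M_A$ along the unique $W$-algebra map
\[
\tau: A \to W((A/pA)^{\perf})
\]
which lifts the natural map and sends each $t_i$ to its Teichm\"uller representative. The map $\tau$ intertwines $\sigma$ with the Frobenius lift $t_i \mapsto t_i^{p^a}$ on $A$.

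If $M$ is a lattice in a log-$F^a$-isocrystal $\calE$, we put $\calE^\flat = M^\flat[1/p]$, which does not depend on $M$. We define the Hodge polygons and the height of $M$ to be those of $M^\flat$.
\end{defn}

\section{Extension of lattices}
\label{sec:ext}

In this section we show that any generic lattice in a log-isocrystal extends after a good alteration. The construction takes place on charts, and the connection enters only at the end.

\subsection{Marked modules}

\begin{defn}
A \emph{marked module} over a chart $A$ is a pair $(N, \Lambda)$, where $N$ is a finite projective $A[1/p]$-module and $\Lambda$ is an $A_\eta$-lattice in $N \otimes_A A_\eta$. A \emph{model} of $(N,\Lambda)$ is a finite projective $A$-submodule $L \subset N$ with $L[1/p] = N$ and $L \otimes_A A_\eta = \Lambda$.
\end{defn}

\begin{lemma} \label{L:models}
\begin{enumerate}
\item[(a)] If $(N,\Lambda)$ has a model, then that model is $N \cap \Lambda$.
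\item[(b)] If $(N,\Lambda)$ has a model, then so does its pullback along any lift.
\item[(c)] If $(N \oplus N', \Lambda \oplus \Lambda')$ has a model, then so does $(N, \Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Lemma~\ref{L:generic}, and (b) follows by pulling back the model. In (c), the model equals $(N \cap \Lambda) \oplus (N' \cap \Lambda')$ by (a), so its first summand is a model of $(N,\Lambda)$.
\end{proof}

\begin{prop} \label{P:flatten}
Let $(N,\Lambda)$ be a marked module over a chart $A$. Then there is a good alteration of $\Spec A/pA$ (with its boundary) which is covered by charts $B$, each admitting a lift $g: A \to B$ such that $g^*(N,\Lambda)$ has a model.
\end{prop}
\begin{proof}
Choose $N'$ with $N \oplus N'$ free, and choose any $A_\eta$-lattice in $N' \otimes_A A_\eta$. By Lemma~\ref{L:models}(c), we may replace $(N,\Lambda)$ by the direct sum. After scaling a basis, we then have a finite projective $A$-submodule $L \subset N$ with $L[1/p] = N$, and an integer $e \geq 0$, such that
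\[
p^e L_\eta \subseteq \Lambda \subseteq L_\eta, \qquad L_\eta = L \otimes_A A_\eta.
\]
We prove the claim for all $A, N, \Lambda$ admitting such an $L$, by induction on $e$. For $e = 0$, $L$ is a model.

Suppose $e>0$, and put $\Lambda_1 = \Lambda + p L_\eta$, so that
\[
p^{e-1} \Lambda_1 \subseteq \Lambda \subseteq \Lambda_1.
\]
The quotient $L_\eta/\Lambda_1$ of the generic fibre of $L/pL$ is a rational section of a Grassmann bundle over $\Spec A/pA$. Take the closure of this section, and let $Y_1$ be a good alteration of that closure. On $Y_1$, the generic quotient extends to a locally free quotient $Q$ of the pullback of $L/pL$.

Cover $Y_1$ by finitely many charts $B_j$, choose lifts $g_j: A \to B_j$, and put
\[
L_j = \ker\bigl( g_j^* L \to Q(B_j/pB_j) \bigr).
\]
A finite projective $B_j/pB_j$-module has projective dimension at most $1$ over $B_j$, so $L_j$ is finite projective. Also $L_j[1/p] = g_j^* N$, and by flatness $L_j \otimes B_{j,\eta} = g_j^* \Lambda_1$. The induction hypothesis therefore applies to $g_j^*(N,\Lambda)$. It gives a good alteration $Y_{2,j}$ of $\Spec B_j/pB_j$, together with charts and lifts.

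By Lemma~\ref{L:dominate}, there is a good alteration $Y'$ of $Y_1$ which factors through $Y_{2,j}$ over each $\Spec B_j/pB_j$. Cover $Y'$ by charts each of which maps into one of the given charts of some $Y_{2,j}$. Composing lifts and applying Lemma~\ref{L:models}(b) completes the induction.
\end{proof}

\subsection{The extension theorem}

\begin{theorem} \label{T:extension}
Let $\calE$ be a log-isocrystal on a smooth pair $(Y,Z)$, and let $M$ be a generic lattice in $\calE$. Then there is a good alteration $f: Y' \to Y$ such that $f^*M$ extends to a lattice in $f^* \calE$. The extension is unique. A morphism of log-isocrystals which carries one lattice into another at the generic point does so everywhere.
\end{theorem}
\begin{proof}
The last two assertions follow from Lemma~\ref{L:generic}.

For existence, cover $Y$ by finitely many charts $A$, and apply Proposition~\ref{P:flatten} to each $(\calE_A, M_{A,\eta})$. Combine the resulting alterations using Lemma~\ref{L:dominate} and Lemma~\ref{L:models}(b). We obtain a good alteration $f: Y' \to Y$, covered by charts $B$ with lifts $g: A \to B$, such that each $g^*(\calE_A, M_{A,\eta})$ has a model. Whichever lift $g$ was produced, \eqref{eq:crystal} identifies this marked module with
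\[
\bigl( (f^* \calE)_B, \, (f^*M)_{B,\eta} \bigr).
\]
By Lemma~\ref{L:models}(a), its model is $L_B = (f^* \calE)_B \cap (f^*M)_{B,\eta}$.

Both terms of this intersection are stable under the logarithmic derivations of $B$, so $L_B$ inherits an integrable log-connection. This connection is topologically quasi-nilpotent, because $L_B/p^nL_B$ injects into $(f^*M)_{B,\eta}/p^n$ for all $n$, and $f^*M$ is a crystal. Thus $L_B$ defines a lattice in $f^*\calE$ over $\Spec B/pB$. By uniqueness, these lattices agree with one another and with $f^*M$ wherever two of them are defined. Hence they glue.
\end{proof}

\begin{remark}
In this proof, the degree of $f$ grows only when de Jong's theorem is invoked. Wherever resolution of singularities of pairs can be used in its place, for instance on surfaces, $f$ may be taken birational.
\end{remark}

Some modification is needed even for the trivial isocrystal. The following is a version of the example of Raynaud and Gabber \cite[\S 6]{djo}.

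\begin{example} \label{E:plane}
Take $Y = \AAA^2_k$, $Z = \emptyset$, and $A = W\langle x,y \rangle$. The submodule
\[
L = \{(u,v) \in A^2: x^p u + y^p v \equiv 0 \pmod{p}\}
\]
is stable under the trivial connection, and defines a lattice away from the origin. The quotient $A^2/L$ is the ideal $(x^p,y^p)$ of $k[x,y]$. This is torsion-free over $k[x,y]$, so $L = A[1/p]^2 \cap (L \otimes A_\eta)$, and $L$ is the only candidate for a model. But the ideal has depth $1$ at the origin, hence projective dimension $2$ over $A$. So $L$ is not projective.
\end{example}

\section{Semistable reduction for $F$-crystals}
\label{sec:frob}

\subsection{Extending a given lattice}

\begin{theorem} \label{T:semistable}
Let $\calE$ be an overconvergent $F^a$-isocrystal on a smooth variety $X$. Let $M$ be a lattice in the restriction of $\calE$ to a dense open subset of $X$. Then $\calE$ has a semistable model $(Y,Z,f,\overline{\calE})$ such that $f^*M$ extends to a lattice $\overline{M}$ in $\overline{\calE}$. If $M$ has height in $[0,d]$, then so does $\overline{M}$.
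\end{theorem}
\begin{proof}
Choose a semistable model by Theorem~\ref{T:Kedlaya}. The pullback of $M$ is a generic lattice in $\overline{\calE}$, so Theorem~\ref{T:extension} applies to it. The inclusions defining the height may be checked at the generic point.
\end{proof}

\subsection{Prescribing the generic Hodge polygon}

To produce generic lattices, we work over the perfect closure of the function field. There one has no connection to respect, and Frobenius restores horizontality afterwards.

\begin{lemma} \label{L:deperfect}
Let $\calE$ be a log-$F^a$-isocrystal on a smooth pair $(Y,Z)$, and put $\kappa = k(Y)^{\perf}$. Let $\Lambda$ be a $W(\kappa)$-lattice in the fibre of $\calE$ at $\Spec \kappa$. Then for some $n \geq 0$, there is a generic lattice in $\calE$ whose fibre at $\Spec \kappa$ is $\phi^n(\Lambda)$.
\end{lemma}
\begin{proof}
Choose a chart $A$ disjoint from $Z$, with the Frobenius lift $t_i \mapsto t_i^{p^a}$. A finite $A$-submodule spanning $\calE_A$ becomes free over the discrete valuation ring $A_{(p)}$. So after shrinking the chart, $\calE_A$ has a basis $\be$.

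View $A_{(p)}$ inside $W(\kappa)$ via $\tau$, and let $G \in \GL_r(W(\kappa)[1/p])$ be such that $\be G$ is a basis of $\Lambda$. The subring $\bigcup_i \sigma^{-i}(A_{(p)})$ surjects onto $\kappa$, so is dense in $W(\kappa)$. A small perturbation of $G$ does not change $\Lambda$. We may thus assume that $\sigma^i(G)$ has entries in the field $A_{(p)}[1/p]$ for some $i$. After shrinking again, $\sigma^i(G) \in \GL_r(A[1/p])$. Then $\sigma^{i*} \Lambda$ is spanned by a basis $\be'$ of $\sigma^{i*} \calE_A$.

Pullback by $\sigma$ carries integral differential $1$-forms to multiples of $p$. Hence for $j$ large, the connection matrix of the basis $\sigma^{j*} \be'$ is integral and divisible by $p$. The $A$-span of this basis is then a crystal, as its connection is trivial modulo $p$. Its image under the iterated Frobenius structure $\sigma^{(i+j)*} \calE \cong \calE$ is the desired generic lattice, with $n = i+j$.
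\end{proof}

We recall the converse of Mazur's inequality, due to Kottwitz and Rapoport \cite{kr}. Given an $F^a$-isocrystal over an algebraically closed field, let $\mu$ be a convex polygon with integer vertices and integer slopes which lies on or below the Newton polygon and has the same endpoints. Then $\mu$ is the Hodge polygon of some lattice.

\begin{theorem} \label{T:Mazur}
Let $\calE$ be an overconvergent $F^a$-isocrystal on a smooth variety $X$. Let $\mu$ be a convex polygon with integer vertices and integer slopes, lying on or below the generic Newton polygon of $\calE$ and having the same endpoints. Then $\calE$ has a semistable model in which $\overline{\calE}$ admits a lattice with generic Hodge polygon $\mu$.
\end{theorem}
\begin{proof}
Start with any semistable model, and let $\overline{\kappa}$ be an algebraic closure of $\kappa = k(Y)^{\perf}$. By \cite{kr}, the fibre of $\overline{\calE}$ at $\overline{\kappa}$ contains a lattice $\Lambda$ with Hodge polygon $\mu$. The union of the rings $W(\kappa')$, for $\kappa'/\kappa$ finite, is dense in $W(\overline{\kappa})$. So $\Lambda$ is defined over some $\kappa'$. This $\kappa'$ is the perfect closure of a finite separable extension of $k(Y)$, so after a good alteration we may assume $\kappa' = \kappa$. Now apply Lemma~\ref{L:deperfect} and then Theorem~\ref{T:extension}.
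\end{proof}

\begin{cor} \label{C:height}
If the generic slopes of $\calE$ lie in $[0,d]$ for an integer $d \geq 1$, then $\calE$ has a semistable model in which $\overline{\calE}$ admits a lattice of height in $[0,d]$.
\end{cor}
\begin{proof}
Write the sum of the generic slopes, which is an integer, as $bd + c$ with $0 \leq c < d$. Let $\mu$ have the slope $d$ with multiplicity $b$, the slope $c$ once if $c>0$, and all remaining slopes $0$. This is the lowest polygon with the given endpoints and slopes in $[0,d]$ whose vertices have integer abscissae. Apply Theorem~\ref{T:Mazur}, and check the height at the generic point.
\end{proof}

\begin{cor} \label{C:BT}
Take $a=1$, and let $\calE$ be an overconvergent $F$-isocrystal on a smooth variety $X$ with generic slopes in $[0,1]$. Then $\calE$ has a semistable model such that $f^* \calE$ is the Dieudonn\'e isocrystal of a $p$-divisible group $G$ on $Y \setminus Z$, whose Dieudonn\'e crystal extends to a log-crystal of height in $[0,1]$ on $(Y,Z)$. If $\calE$ is already the isocrystal of a $p$-divisible group $G_0$ on a dense open subset of $X$, then $G$ may be taken to extend $f^*G_0$.
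\end{cor}
\begin{proof}
On a smooth variety, the Dieudonn\'e functor is an anti-equivalence between $p$-divisible groups and locally free $F$-crystals of height in $[0,1]$ \cite[Main Theorem~1]{dj-dieu}. Apply Corollary~\ref{C:height} for the first assertion and Theorem~\ref{T:semistable} for the second.
\end{proof}

\section{Constant Hodge polygons}
\label{sec:Hodge}

A lattice of height in $[0,1]$ has constant Hodge polygon, because that polygon is determined by its endpoints. In this section we treat larger heights. The construction takes place on the perfection.

\subsection{Lattices in a trivial bundle}

\begin{hypo} \label{H:perfect}
Let $Y$ be a projective variety, put $S = Y^{\perf}$ and $\WW = W(\calO_S)$, and let $d$ be a positive integer.
\end{hypo}

\begin{remark} \label{R:kernel}
Let $Q$ be a $\WW$-module which is locally a quotient $L_1/L_0$ of two $\WW$-lattices in the same module. For instance, $Q$ may be finite locally free over $\WW/p^j$. By Schanuel's lemma, the kernel of any surjection from a $\WW$-bundle onto $Q$ is a $\WW$-bundle. Its formation commutes with pullback to any perfect scheme, because $L_0 \to L_1$ stays injective after such a pullback.
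\end{remark}

\begin{lemma} \label{L:chain}
Under Hypothesis~\ref{H:perfect}, let $L', L$ be $\WW$-lattices with $p^d L \subseteq L' \subseteq L$. After pullback along a projective birational morphism to $Y$, there is a chain of $\WW$-lattices
\[
L' = L_0 \subseteq L_1 \subseteq \cdots \subseteq L_d = L
\]
in which each $L_i/L_{i-1}$ is a locally free $\calO_S$-module.
\end{lemma}
\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Consider the vector bundle $L/pL$ on $S$ and the quotient $L/(L'+pL)$ of its generic fibre. After pullback by a power of the automorphism $\sigma$, both are defined over $Y$. Replace $Y$ by the closure of the corresponding rational section of a Grassmann bundle. The generic quotient then extends to a locally free quotient $Q$ of $L/pL$. Put $L_{d-1} = \ker(L \to Q)$, which is a $\WW$-lattice by Remark~\ref{R:kernel}. The inclusions $p^{d-1}L_{d-1} \subseteq L' \subseteq L_{d-1}$ hold at the generic point, hence everywhere, and the induction hypothesis applies.
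\end{proof}

\begin{lemma} \label{L:present}
Under Hypothesis~\ref{H:perfect}, let $T$ be a finite locally free $\WW/p^d$-module. Then there exist a trivial bundle $\calU = \WW^N$, a $\WW$-lattice $L$ with $p^d \calU \subseteq L \subseteq \calU$, and a surjection $\pi: L \to T$, such that $\calU/L$ is locally free over $\WW/p^d$ and $\pi(p^d \calU) = 0$.
\end{lemma}
\begin{proof}
The sheaf $\WW/p^d$ is the direct limit of $W_d(\calO_Y)$ along $\sigma$, and the assertion is unchanged if $T$ is replaced by $\sigma^* T$. We may thus assume that $T$ comes from a vector bundle on the noetherian scheme $W_d(Y)$.

Let $\calL$ be an ample line bundle on $Y$, and let $[\calL]$ be its Teichm\"uller lift, obtained by applying the Teichm\"uller map to transition functions. Since $W_d(Y)$ is a nilpotent thickening of $Y$, the bundle $[\calL]$ is ample on it. After replacing $\calL$ by a power, there is therefore a surjection
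\[
P = \bigl([\calL]^{-1}\bigr)^{\oplus b} \to T
\]
for some $b$, and $\calL$ is generated by global sections $s_1, \dots, s_c$. The sections $[s_1], \dots, [s_c]$ generate $[\calL]$ over $\WW$, so by duality they make $[\calL]^{-1}$ a local direct summand of $\WW^c$. Hence $P$ is a local direct summand of $\calU = \WW^{bc}$. Take $L = P + p^d \calU$, and let $\pi$ be the composite $L \to L/p^d\calU = P/p^dP \to T$.
\end{proof}

\subsection{Cancelling the jumps}

\begin{prop} \label{P:cancel}
Under Hypothesis~\ref{H:perfect}, let $M$ be a $\WW$-bundle, put $E = M[1/p]$, and let $\Phi: \sigma^* E \to E$ be an isomorphism. Suppose that $M$ has height in $[0,d]$, and that the Newton slopes at the generic point are less than $d$. Then there is a constant isoclinic $F^a$-isocrystal $\calC$, of slope in $(0,d)$, with the following property. After pullback along a projective birational morphism to $Y$, the module $E \oplus \calC^\flat$ contains a $\WW$-lattice with constant Hodge polygon, whose Hodge slopes belong to $\{0,1,d\}$.
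\end{prop}
\begin{proof}
Put $V = p^d \Phi^{-1}: M \to \sigma^* M$, and write $V^{(j)}: M \to \sigma^{j*} M$ for its $j$-th iterate. By the hypothesis on slopes, $V$ is topologically nilpotent at the generic point. So we can choose $m \geq 1$ such that
\begin{equation} \label{eq:nilpotent}
V^{(m)}(M) \subseteq p^{2d} \sigma^{m*} M
\end{equation}
at the generic point, and hence everywhere.

Put $T = \sigma^* M/p^d \sigma^* M$, and choose $\calU, L, \pi$ as in Lemma~\ref{L:present}. We have $p^d \sigma^* M = V\Phi(\sigma^* M) \subseteq V(M)$, so we may define
\[
L' = \ker\bigl( L \xrightarrow{\pi} T \to \sigma^* M / V(M) \bigr).
\]
This is a $\WW$-lattice by Remark~\ref{R:kernel}, and $p^d L' \subseteq p^d \calU \subseteq L'$. By Lemma~\ref{L:chain}, after modifying $Y$ we have a chain
\[
p^d \calU = L_0 \subseteq L_1 \subseteq \cdots \subseteq L_d = L'
\]
whose successive quotients are locally free over $\calO_S$.

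\medskip
\emph{Step 1: the constant isocrystal.}
Put $l = d+m+1$, and read indices modulo $l+1$. Let $\calC$ be the direct sum of $l+1$ copies of $K^N$, numbered $0, \dots, l$. Its Frobenius $\Psi$ carries copy $i$ to copy $i+1$ by $\Psi_i \cdot \sigma$, where
\[
\Psi_i = \begin{cases} p^d & d \leq i \leq l-2 \text{ or } i = l, \\ 1 & 0 \leq i \leq d-1 \text{ or } i = l-1. \end{cases}
\]
Then $\calC$ is isoclinic of slope $d(m+1)/(l+1) \in (0,d)$.

Each copy gives a summand $\calU[1/p]$ of $\calC^\flat$, and $\sigma^* \calU = \calU$ canonically. Define $\WW$-lattices in these summands by
\[
C_i = \sigma^{(i-l)*} L_{\min\{i,d\}} \quad (0 \leq i \leq l-1), \qquad C_l = L,
\]
and put $C = \bigoplus_i C_i$. Note that $C_0 = p^d \calU$. Each $\Psi_i$ carries $\sigma^* C_i$ into $C_{i+1}$, with the following cokernels.
\begin{itemize}
\item For $0 \leq i \leq d-1$, the cokernel is a Frobenius pullback of $L_{i+1}/L_i$, which is locally free over $\WW/p$.
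\item For $d \leq i \leq l-2$, we have $\sigma^* C_i = C_{i+1}$, and the cokernel is $C_{i+1}/p^d C_{i+1}$.
\item For $i = l-1$, the map is the inclusion $L' \subseteq L$.
\item For $i = l$, the cokernel is isomorphic to $\sigma^*(\calU/L)$, which is locally free over $\WW/p^d$.
\end{itemize}
Only the cokernel for $i = l-1$ can vary in type from point to point.

\medskip
\emph{Step 2: gluing $M$ to $C$.}
Define maps $x_i: C_i \to p^{-d}M/M$ by
\begin{equation} \label{eq:glue}
\sigma^* x_{l-1} = p^{-d} \pi|_{L'}, \qquad \sigma^* x_i = V \circ x_{i+1} \quad (d \leq i \leq l-2),
\end{equation}
and $x_i = 0$ for all other $i$. Put $x = \sum_i x_i: C \to E/M$, and
\[
M' = \{(v,c) \in E \oplus C: v \equiv x(c) \pmod{M}\}.
\]
This is an extension of $C$ by $M$, so it is a $\WW$-lattice in $E \oplus \calC^\flat$.

\medskip
\emph{Step 3: the cokernel of Frobenius.}
We may now work over an affine open subset of $S$. Lift $\pi$ to a map $\tilde{\pi}: L \to \sigma^* M$; then $L' = \tilde{\pi}^{-1}(V(M))$. Define $\tilde{x}_i: C_i \to p^{-d}M$ by \eqref{eq:glue} with $\tilde{\pi}$ in place of $\pi$, again with $\tilde{x}_i = 0$ for the other $i$. Since $l-1-d = m$, we have $\sigma^{m*} \tilde{x}_d = V^{(m)} \circ \tilde{x}_{l-1}$. So \eqref{eq:nilpotent} gives
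\begin{equation} \label{eq:small}
\tilde{x}_d(C_d) \subseteq p^d M \subseteq \Phi(\sigma^* M).
\end{equation}

Identify $M \oplus C$ with $M'$ by $(v,c) \mapsto (v + \tilde{x}(c), c)$. In these coordinates, the Frobenius of $E \oplus \calC^\flat$ is
\[
\Phi'(v,c) = \Bigl( \Phi(v) + \sum_i y_i(c_i), \ \Psi(c) \Bigr), \qquad y_i = \Phi \circ \sigma^* \tilde{x}_i - \tilde{x}_{i+1} \circ \Psi_i,
\]
for $v \in \sigma^* M$ and $c_i \in \sigma^* C_i$. We compute the $y_i$.
\begin{itemize}
\item For $0 \leq i \leq d-2$ and for $i = l$, both terms vanish.
\item For $i = d-1$, we have $y_i = -\tilde{x}_d \circ \Psi_{d-1}$, which takes values in $\Phi(\sigma^* M)$ by \eqref{eq:small}.
\item For $d \leq i \leq l-2$, we have $y_i = \Phi V \tilde{x}_{i+1} - p^d \tilde{x}_{i+1} = 0$.
\item For $i = l-1$, we have $y_i = p^{-d} \Phi \tilde{\pi} = V^{-1} \tilde{\pi}$ on $L'$, which takes values in $M$.
\end{itemize}
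It follows that $\Phi'(\sigma^* M') \subseteq M'$, and that
\[
\coker \Phi' \cong \coker(\alpha) \oplus \bigoplus_{i \neq l-1} \coker(\Psi_i: \sigma^* C_i \to C_{i+1}),
\]
where
\[
\alpha: \sigma^* M \oplus L' \to M \oplus L, \qquad \alpha(v,c) = \bigl(\Phi(v) + V^{-1} \tilde{\pi}(c), \ c\bigr).
\]

To identify $\coker(\alpha)$, consider the map
\[
\beta: M \oplus L \to T, \qquad \beta(w,c) = \tilde{\pi}(c) - V(w) \pmod{p^d}.
\]
It is surjective because $\pi$ is, and $\beta \circ \alpha = 0$ because $V\Phi = p^d$. Conversely, suppose $\beta(w,c) = 0$. Then $\tilde{\pi}(c) = V(w) - p^d v = V(w - \Phi(v))$ for some $v \in \sigma^* M$. Hence $c \in L'$ and $(w,c) = \alpha(v,c)$. Therefore $\coker(\alpha) \cong T$.

We conclude that locally on $S$, the module $\coker \Phi'$ is the direct sum of a free $\WW/p$-module and a free $\WW/p^d$-module. Cokernels commute with base change and $S$ is connected. So the Hodge polygon of $M'$ is constant, with slopes in $\{0,1,d\}$.
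\end{proof}

\subsection{Uniform logarithmic lattices}

\begin{theorem} \label{T:Hodge}
Let $\calE$ be an overconvergent $F^a$-isocrystal on a smooth variety $X$, whose generic slopes lie in $[0,d)$ for an integer $d \geq 1$. Then there exist a constant isoclinic $F^a$-isocrystal $\calC$, a semistable model $(Y,Z,f,\overline{\calE})$ of $\calE$, and a lattice in $\overline{\calE} \oplus \calC$ whose Hodge polygon is constant on $Y$ and has slopes in $\{0,1,d\}$.
\end{theorem}
\begin{proof}
By Corollary~\ref{C:height}, choose a semistable model with a lattice $M$ of height in $[0,d]$. Apply Proposition~\ref{P:cancel} to $M^\flat$, and replace $Y$ by a good alteration of the modification which occurs there. We now have a semistable model and a $\WW$-lattice $M'$ in $(\overline{\calE} \oplus \calC)^\flat$ with the required Hodge polygons.

By Lemma~\ref{L:deperfect}, for some $n$ the generic fibre of $\phi^n(M')$ comes from a generic lattice in $\overline{\calE} \oplus \calC$. By Theorem~\ref{T:extension}, after one more good alteration this generic lattice extends to a lattice $M''$. The $\WW$-lattices $(M'')^\flat$ and $\phi^n(M')$ agree at the generic point, so they are equal. Hence $M''$ has the same Hodge polygons as $M'$.
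\end{proof}

\begin{remark}
On a lattice with constant Hodge polygon, Frobenius is locally given, in suitable bases of $\sigma^* M_A$ and $M_A$, by the diagonal matrix with entries $p^{h_1}, \dots, p^{h_r}$. To see this, divide by $p^{h_1}$. The resulting matrix is integral and has constant rank modulo $p$, so locally one can split off an identity block of that size. The remaining block vanishes at every point of the reduced scheme $\Spec A/pA$, so it is divisible by $p$, and one repeats. Thus the lattice of Theorem~\ref{T:Hodge} is uniform in the sense of \cite{ogus}.
\end{remark}

The summand $\calC$ cannot be omitted in general.

\begin{example} \label{E:elliptic}
Let $X$ be a smooth curve carrying a generically ordinary elliptic curve with a supersingular fibre. Let $(M_0,F)$ be its Dieudonn\'e crystal. Take $a=2$, and let $\calE = M_0[1/p]$ with $\Phi = F^2$. We claim that $\calE^\flat$ has no $\WW$-lattice with constant Hodge polygon. The hypotheses persist under any alteration by a smooth curve, so the same is then true after any such alteration.

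Suppose that $M$ has Hodge slopes $1-j, 1+j$ everywhere, with $j \geq 0$. At each geometric point, $\phi$ is an isometry of the Bruhat--Tits tree of the fibre of $\calE$, and it moves the vertex $M$ a distance $2j$. At the geometric generic point, $M_0$ has a basis $\be_0, \be_1$ with $F\be_i = p^i \be_i$. So $F$ translates the corresponding apartment by $1$, and $\phi$ translates it by $2$. Consequently $j \geq 1$, and $M$ lies at distance $j-1$ from the apartment.

Suppose $j>1$. The map $p^{j-1}\Phi$ is integral and has rank $1$ modulo $p$ at every point, so $M_1 = pM + p^{j-1}\phi(M)$ is a $\WW$-lattice. At each point, it is the neighbor of $M$ on the path to $\phi(M)$. At the generic point it is thus one step closer to the apartment, and $\phi$ moves it a distance $2j-2$. At any other point this distance is at most $2j-2$ by Remark~\ref{R:semicontinuity}, and at least $2j-2$ by the triangle inequality. Hence $M_1$ again has constant Hodge polygon, with $j$ replaced by $j-1$.

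We may therefore assume $j=1$. Then $M = p^b F^c(M_0^\flat)$ for some $b,c \in \ZZ$ at the generic point, and hence everywhere. But at a supersingular point $F^2 M_0 = pM_0$, so the Hodge slopes of $M$ there are $1,1$. This is a contradiction.
\end{example}

\section{Conclusion: what remains open}
\label{sec:end}

\subsection{Removing the constant summand}

Example~\ref{E:elliptic} uses both the condition $a=2$ and the fact that the rank is $2$. It leaves room for the following.

\begin{question}
Let $\calE$ be an overconvergent $F^a$-isocrystal. Does some multiple $\calE^{\oplus n}$ have a semistable model carrying a lattice with constant Hodge polygon? When $a = 1$, can one take $n=1$?
\end{question}

\subsection{Geometric origin}

A smooth projective family, with torsion-free crystalline cohomology and with locally free Hodge cohomology degenerating to de Rham cohomology, gives rise to an $F$-crystal with constant Hodge polygon. Theorem~\ref{T:Hodge} shows that, up to alterations and constant summands, possessing such an integral structure imposes no condition on an overconvergent $F$-isocrystal. It does not construct a family, and the Hodge numbers it produces depend on many choices.

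For slopes in $[0,1]$, Corollary~\ref{C:BT} supplies a $p$-divisible group. Over a finite field, Drinfeld \cite{drinfeld} asks for an abelian scheme, under the necessary conditions on weights and Frobenius traces; see also \cite{kp}. Our methods do not decide this question, even on a curve.

\end{document}
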